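\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bottom=3cm, top=3cm, left=3.5cm, right=3.5cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MCP}{\mathrm{MCP}}
\DeclareMathOperator{\spn}{span}

\title[Measure contraction and normality of geodesics]{Measure contraction, normality of geodesics and optimal transport in sub-Riemannian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

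\begin{abstract}
We prove that, on a complete sub-Riemannian manifold satisfying the measure contraction property, every geodesic is normal and geodesics do not branch. No assumption is made on rank, step, analyticity or regularity of the distance, and abnormal geodesics are allowed. Consequently, under this synthetic Ricci lower bound, geodesics are smooth, the minimizing Sard conjecture holds, and the Monge problem is well posed. The proof rests on a splitting argument for nilpotent control problems, which replace the linear quadratic models when the Kalman condition fails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Optimal transport is the basis of a comparison theory for sub-Riemannian manifolds \cite{BR19,BMR26}, whose model spaces are linear quadratic (LQ) control problems. Rizzi and Schiavoni Piazza \cite{RS26} recently developed the transport theory of these models under the Kalman condition. On a manifold, the Kalman condition for the linearization along a geodesic corresponds to the geodesic not being abnormal. Accordingly, the theory usually excludes abnormal geodesics, or controls them by a hypothesis added to the curvature bound.

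In this work we show that the curvature bound controls them by itself. The measure contraction property, which is the weakest of the usual synthetic Ricci lower bounds, rules out both strictly abnormal and branching geodesics.

\subsection{Sub-Riemannian geodesics}

Let $M$ be a connected smooth $n$-manifold, with smooth bracket-generating vector fields $X_1,\dots,X_k$, not necessarily independent. Assume that the associated Carnot--Carath\'eodory distance $d$ is complete, and let $\mm$ be a smooth positive measure. We call $(M,d,\mm)$ a \emph{sub-Riemannian metric measure space}. A \emph{geodesic} is a length-minimizing curve with constant speed. It is \emph{normal} if it is the projection of a trajectory of the Hamiltonian
\begin{equation}\label{eq:H}
H(\lambda)=\frac12\sum_{i=1}^k\langle\lambda,X_i\rangle^2,\qquad \lambda\in T^*M,
\end{equation}
and \emph{abnormal} if its control is a critical point of the end-point map. A geodesic can be both. Geodesics that are not normal are called \emph{strictly abnormal}.

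Strictly abnormal geodesics exist \cite{Mon94}, and they need not be smooth \cite{CJM25}. Geodesics can branch \cite{MR20}, even for real-analytic structures \cite{RSS26}. The \emph{minimizing Sard conjecture} asserts that the abnormal geodesics issuing from a point reach only a null set; see \cite{RT05,Agr14}, and \cite{Rif23} for partial results. Its analogue for arbitrary abnormal curves was recently disproved \cite{LRT26}.

\subsection{Measure contraction}

The measure contraction property $\MCP(K,N)$ of Ohta and Sturm \cite{Oht07,Stu06} bounds from below the volume of a set contracted to a point along geodesics (see Definition \ref{def:MCP}). It holds on Heisenberg groups \cite{Jui09}, and on compact real-analytic structures and Carnot groups of step two \cite{BaR20}. It fails for the Martinet and Engel structures \cite{BoR25}, and for some smooth structures of step two \cite{RZ26}. Our main result is the following (see Theorem \ref{thm:main}).

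\begin{thm}[Normality and non-branching]\label{thm:main-intro}
Let $(M,d,\mm)$ be a sub-Riemannian metric measure space satisfying $\MCP(K,N)$ for some $K\in\R$ and $N<\infty$. Then:
\begin{enumerate}[(i)]
\item every geodesic is normal, and in particular smooth;
\item two geodesics $[0,1]\to M$ that agree on a non-trivial interval coincide;
\item for every $x\in M$, the endpoints of the abnormal geodesics issuing from $x$ form a set of measure zero.
\end{enumerate}
\end{thm}

\begin{rem}
Item (ii) is a sub-Riemannian counterpart of Deng's non-branching theorem for $\mathrm{RCD}(K,N)$ spaces \cite{Den25}. It is false for general $\MCP$ spaces, as $(\R^2,\ell^\infty)$ shows. The theorem does not exclude abnormal geodesics, which are present in many Carnot groups of step two.
\end{rem}

\subsection{Optimal transport}

For the cost $d^2$ and an absolutely continuous initial measure, existence and uniqueness of optimal maps has been established for:
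\begin{itemize}
\item Heisenberg groups \cite{AR04};
\item structures whose squared distance is locally Lipschitz, or locally semi-concave, in charts away from the diagonal \cite{AL09,FR10};
\item $\MCP$ spaces that are assumed to be non-branching, or essentially non-branching \cite{CH15,CM17}.
\end{itemize}
The last hypothesis is hard to verify in sub-Riemannian geometry, a difficulty discussed in \cite{BoR25}. By Theorem \ref{thm:main-intro} it is automatic, and we obtain the following (see Section \ref{sec:consequences}).

\begin{thm}[Well-posedness]\label{thm:monge}
Under the assumptions of Theorem \ref{thm:main-intro}, let $\mu_0,\mu_1\in P_2(M)$, with $\mu_0\ll\mm$. Then the optimal plan for the cost $d^2$ is unique and is induced by a map. The optimal dynamical plan is unique and is concentrated on normal geodesics. The displacement interpolation satisfies $\mu_t\ll\mm$ for all $t\in[0,1)$.
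\end{thm}

\subsection{Obstructions to curvature bounds}

By Theorem \ref{thm:main-intro}, a single strictly abnormal or branching geodesic prevents $\MCP(K,N)$, for all $K,N$ and every smooth measure. The proof also gives an obstruction carried by normal geodesics. Recall that an \emph{abnormal covector} annihilates the image of the differential of the end-point map, and determines an intrinsic Hessian on the kernel of that differential.

\begin{thm}[Second-order obstruction]\label{thm:hessian}
Under the assumptions of Theorem \ref{thm:main-intro}, every geodesic contains a segment on which, for every abnormal covector, the Hessian of the end-point map is either zero or indefinite.

In particular, a Carnot group having the Engel group as a graded quotient satisfies no $\MCP(K,N)$.
\end{thm}

The last statement was proved by Borza and Rizzi \cite{BoR25} conditionally on the minimizing Sard property, using the optimal synthesis of the Martinet structure. They also conjectured a general second-order obstruction, in terms of the Goh and Legendre conditions.

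\subsection{Method}

We rescale the energy minimization problem around a geodesic. The limit is a control problem with quadratic cost and nilpotent dynamics. At a normal geodesic satisfying the Kalman condition one obtains a time-dependent LQ problem, while in general the limit is nonlinear and need not be controllable. The proof has three parts.

In Section \ref{sec:loops} we show that $\MCP$ forces the limit to be locally controllable. We combine the Gaussian subsolutions of Cheeger and Yau \cite{CY81} with the relation between diffusions and regular controls found by Ben Arous and L\'eandre \cite{BL91}.

In Section \ref{sec:splitting} we assume that a smooth geodesic fails to be normal at a finite order, and we blow up at that order. As in the splitting theorem \cite{CG71}, the two Busemann functions of the limit line add up to zero. The Hopf--Cole transform and H\"ormander's theorem then make them smooth, and their differential provides the missing Lagrange multiplier.

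In Section \ref{sec:normality} we show that a geodesic containing a normal arc can never leave the corresponding Hamiltonian trajectory. It is therefore enough to find one smooth arc in each geodesic. This is done in Appendix \ref{app:arcs}, by adapting an argument of Sussmann \cite{Sus14}.

\section{The cost function near a geodesic}

\subsection{Problem statement}

A curve has \emph{control} $u\in L^2([s,t],\R^k)$ if $\dot\gamma=\sum_iu_iX_i(\gamma)$. The least value of the energy $\frac12\|u\|^2$ among curves from $x$ to $y$ is $d(x,y)^2/(2(t-s))$. It is attained precisely by geodesics, with their \emph{minimal control}. Norms of controls are $L^2$ norms unless otherwise stated. A control is \emph{regular} if the end-point map is a submersion there. Intervals always have positive length. We refer to \cite{ABB20} for background.

Let $\gamma$ have control $u$, and let $P_t$ be the local flow of $\sum_iu_i(t)X_i$ starting at time $t_0$. If there is $p\in T^*_{\gamma(t_0)}M$ such that
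\begin{equation}\label{eq:normal}
u_i(t)=\big\langle p,(P_t^*X_i)(\gamma(t_0))\big\rangle,\qquad i=1,\dots,k,
\end{equation}
on an interval, then $(P_t^{-1})^*p$ is a trajectory of \eqref{eq:H}, and $\gamma$ is normal on that interval. Since $d$ is complete, trajectories of \eqref{eq:H} are defined for all times.

We write $XF=(X_1F,\dots,X_kF)$ and $\Delta F=\sum_i\mathrm{div}_\mm((X_iF)X_i)$. If $F$ is $L$-Lipschitz for $d$, its distributional derivatives satisfy $|XF|\le L$ almost everywhere \cite{GN98}. By Friedrichs' lemma, a continuous function with locally bounded derivatives along given smooth vector fields is a locally uniform limit of smooth functions, with convergence of those derivatives in $L^2_{\mathrm{loc}}$. This justifies the chain rules and the choices of test functions below.

\subsection{Sub-Laplacian comparison}

The condition $\MCP(K,N)$ becomes weaker as $K$ decreases and $N$ increases, so we only need it for $K<0$ and $N>1$.

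\begin{Def}[Measure contraction property]\label{def:MCP}
The space $(M,d,\mm)$ satisfies $\MCP(K,N)$ if the following holds for all $x\in M$ and all Borel sets $A$ with $0<\mm(A)<\infty$. There is a measure $\Pi$ on the geodesics $\gamma:[0,1]\to M$ issuing from $x$ such that $e_{1\sharp}\Pi=\mm|_A$ and
\[
e_{t\sharp}\left(t\Big(\frac{\sinh(t\theta)}{\sinh\theta}\Big)^{N-1}\Pi\right)\le\mm,\qquad \theta=\sqrt{\frac{-K}{N-1}}\,d(x,\gamma(1)),\qquad t\in[0,1].
\]
Here $e_t(\gamma)=\gamma(t)$.
\end{Def}

From now on we assume that $(M,d,\mm)$ satisfies $\MCP(K,N)$. The proof of Theorem \ref{thm:main-intro} uses this only through the next lemma. We prove it by an argument of Gigli \cite{Gig15}, which does not require uniqueness of geodesics.

\begin{lem}\label{lem:laplace}
There is $N_0$ such that, for every $x\in M$, the function $f=\frac12d(x,\cdot)^2$ satisfies $|Xf|^2=2f$ almost everywhere in the ball $B_1(x)$, and $\Delta f\le N_0$ there in the sense of distributions.
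\end{lem}

\begin{proof}
Take $A=B_1(x)$. Then $\mm_t:=e_{t\sharp}\Pi\le t^{-N_0}\mm$ for some $N_0=N_0(K,N)$. Let $0\le\psi\in C_c^\infty(A)$, $\eta\ge0$ and $F=f+\eta\psi$. We have
\[
\int\big(F(\gamma(1))-F(\gamma(t))\big)\,d\Pi\le\frac12\int_t^1\!\!\int|XF|^2\,d\mm_s\,ds+(1-t)\int_Af\,d\mm.
\]
For smooth $F$ this is Young's inequality along each geodesic. It extends by approximation, because the measures $\mm_s$ have bounded densities. The left-hand side is at least $(1-t^2)\int_Af\,d\mm+\eta(1-t^{-N_0})\int\psi\,d\mm$. As $s\to1$, the density of $\mm_s$ converges weakly-$*$ to the indicator of $A$. Dividing by $1-t$ and letting $t\to1$, we obtain
\[
\int_Af\,d\mm-\eta N_0\int\psi\,d\mm\le\frac12\int_A|Xf+\eta X\psi|^2\,d\mm.
\]
Since $|Xf|^2\le2f$, the case $\eta=0$ gives the first claim. Differentiating at $\eta=0$ then gives the second.
\end{proof}

\subsection{The reduced cost}\label{sec:reduced}

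Fix $o\in M$. Let $u(t,x)\in\R^k$ and $\phi(t,x)\in\R$ be smooth near $(0,o)$, with
\begin{equation}\label{eq:pair}
\partial_t\phi+u\cdot X\phi=\tfrac12|u|^2.
\end{equation}
Let $P_t$ be the local flow of $\sum_iu_iX_i$, with $P_0=\mathrm{id}$, and set
\[
Y_i(t)=P_t^*X_i,\qquad \Delta_t=P_t^*\Delta,\qquad g(t,y)=(u-X\phi)(t,P_ty).
\]
For a small $T>0$, times $-T\le s<t\le T$, and points $x,y$ near $o$, the \emph{reduced cost} is
\[
c(s,x;t,y)=\frac{d(P_sx,P_ty)^2}{2(t-s)}-\phi(t,P_ty)+\phi(s,P_sx).
\]
The curve $P_t(y(t))$ has control $u+v$ if and only if $\dot y=\sum_iv_iY_i(t,y)$. By \eqref{eq:pair}, along such a curve we have $\frac12|u+v|^2-\frac{d}{dt}\phi=\frac12|v|^2+g\cdot v$. Geodesics between points near $o$ stay near $o$, and hence
\begin{equation}\label{eq:value}
c(s,x;t,y)=\min\left\{\int_s^t\Big(\frac{|v|^2}2+g\cdot v\Big)\ \middle|\ \dot y=\sum_iv_iY_i,\quad y(s)=x,\quad y(t)=y\right\}.
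\end{equation}
In particular, $c$ satisfies the triangle inequality, and $c(s,x;t,x)\le0$. By Lemma \ref{lem:laplace}, there is a constant $N_1$ such that
\begin{equation}\label{eq:HJ}
\partial_tc+\frac12|Yc-g|^2=0,\qquad \Delta_tc\le\frac{N_1}{t-s},
\end{equation}
in the variables $(t,y)$. The same upper bound holds for $\Delta_sc$ in the variable $x$.

We will use two weak maximum principles. Let $F$ be continuous, with bounded derivatives along $\partial_t,Y_1,\dots,Y_k$.
\begin{itemize}
\item If $\partial_tF\le\sigma\Delta_tF$ in a cylinder, with $\sigma>0$, and $F\le0$ on the parabolic boundary, then $F\le0$.
\item If, at a fixed time, $\Delta_tF$ is bounded below by a positive constant in a ball, and $F\le0$ on its boundary, then $F\le0$.
\end{itemize}
Both follow by testing with $(F-\eta)_+$, for $\eta>0$, against the measure $P_t^*\mm$.

\subsection{Blow-ups}\label{sec:blowup}

We recall the weighted nilpotent approximation \cite{BS90,Her91}; see also \cite{Bel96}.

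\begin{prop}\label{prop:nilpotent}
Let $Z_1,\dots,Z_q$ be smooth vector fields near $o$, with integer weights $d_j\ge1$. Suppose that their brackets of total weight at most $r$ span $T_oM$. Then there are coordinates centered at $o$, and integers $\min_jd_j\le\omega_l\le r$, with the following properties. For $\delta_\eps(y)=(\eps^{\omega_1}y_1,\dots,\eps^{\omega_n}y_n)$, the limits
\[
\hat Z_j=\lim_{\eps\to0}\eps^{d_j}\delta_\eps^*Z_j
\]
exist in $C^\infty_{\mathrm{loc}}(\R^n)$. The fields $\hat Z_j$ are bracket-generating at every point of $\R^n$.
\end{prop}

Each $\hat Z_j$ is polynomial and $\delta_\eps$-homogeneous of negative degree. Such fields span a finite-dimensional nilpotent Lie algebra, whose elements have polynomial, volume-preserving flows. We apply the proposition in two situations.

\medskip\noindent\emph{Type I.} Suppose that $g(t,o)=\kappa t^m+O(t^{m+1})$, for an integer $m\ge0$ and $\kappa\in\R^k$. Give the field $Y_{ij}=\partial_t^jY_i(0)$ the weight $m+1+j$. Only finitely many of these fields matter, since those of large weight have zero limit. Set $(a,b)=(1,m+1)$ and $I=\R$.

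\medskip\noindent\emph{Type II.} Suppose that $g\equiv0$. Let $r$ bound the step of the structure near $o$. Choose $I=[s_0,t_0]\subset(-T,0)$ minimizing the dimension of the span of the $r$-jets at $o$ of the fields $Y_i(t)$, $t\in I$. This span is then the same for all subintervals of $I$. Apply Proposition \ref{prop:nilpotent}, with all weights equal to one, to finitely many of these fields whose jets generate the span. Set $(a,b)=(0,1)$.

\medskip
In both cases we define
\begin{gather*}Y_i^\eps(t)=\eps^b\delta_\eps^*Y_i(\eps^at),\qquad \Delta^\eps=\eps^{2b}\delta_\eps^*\Delta_{\eps^at},\qquad g^\eps(t,y)=\eps^{a-b}g(\eps^at,\delta_\eps y),\\
c^\eps(s,x;t,y)=\eps^{a-2b}c(\eps^as,\delta_\eps x;\eps^at,\delta_\eps y).
\end{gather*}
These objects satisfy \eqref{eq:value} and \eqref{eq:HJ}, with the same $N_1$. By Taylor's formula, in $C^\infty_{\mathrm{loc}}(I\times\R^n)$ we have
\[
Y_i^\eps\to\hat Y_i,\qquad \Delta^\eps\to\hat\Delta=\sum_i\hat Y_i^2,\qquad g^\eps\to\hat g(t).
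\]
In type I, $\hat Y_i(t)=\sum_jt^j\hat Y_{ij}/j!$ is polynomial in $t$. Moreover $\hat g=\kappa t^m$, since all $\omega_l\ge m+1$. In type II, $\hat g=0$. In both types, the span of the fields $\hat Y_i(t)$ is the same for all subintervals of $I$, and it is bracket-generating everywhere. We call
\begin{equation}\label{eq:limit}
\dot y=\sum_iv_i\hat Y_i(t,y)
\end{equation}
the \emph{limit system}.

\begin{lem}[Compactness]\label{lem:compact}
Let the times $s<t$ and the initial point $x$ vary in compact sets. There is $C_0$ such that, for small $\eps$ and all $y$, a control $v$ realizing $c^\eps(s,x;t,y)$ satisfies
\begin{equation}\label{eq:coercive}
\|v\|^2\le4c^\eps(s,x;t,y)+C_0(t-s).
\end{equation}
Trajectories of the rescaled systems with controls bounded in $L^1$ stay in a compact set as $\eps\to0$. If the initial data converge and the controls converge weakly in $L^2$, they converge uniformly to a trajectory of \eqref{eq:limit}.
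\end{lem}

\begin{proof}
In type II, \eqref{eq:coercive} is clear. In type I, before rescaling, we have $|g(t,y)|\le C(|t|^m+|y|)$, and $|y|\le|x|+C\|v\|_{L^1}$ along a trajectory. After rescaling, this gives $|g^\eps|\le C+C\eps\|v\|_{L^1}$ along the trajectory. Since $\|v\|_{L^1}^2\le(t-s)\|v\|^2$, estimate \eqref{eq:coercive} follows.

The limit system is triangular, so its trajectories are bounded in terms of $|x|$ and $\|v\|_{L^1}$. The remaining claims follow from Gronwall's lemma and the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Controllability of the limit system}\label{sec:loops}

\subsection{Brownian end-points}

The next lemma is a nilpotent case of the results of \cite{BL91,AKS93}. We include a short proof.

\begin{lem}\label{lem:brownian}
Let $G$ be a Carnot group with first layer $V$. Let $\xi_1,\dots,\xi_k:[0,1]\to V$ be smooth, and assume that their values on any subinterval span $V$. Denote by $\mathcal E(v)$ the end-point of the left-invariant system $\dot z=\sum_iv_i\xi_i(t)(z)$, starting at the identity. Denote by $\mathcal E(\dot B)$ the end-point of the corresponding Stratonovich equation, driven by a Brownian motion $B$. Then, almost surely, $\mathcal E(\dot B)=\mathcal E(v)$ for some regular control $v\in L^2$.
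\end{lem}

\begin{proof}
We first find one regular control, by Krener's argument. Among the maps
\[
(s_1,\dots,s_j)\mapsto\exp(s_1\xi_{i_1}(t_1))\cdots\exp(s_j\xi_{i_j}(t_j)),\qquad 0<t_1<\dots<t_j<1,
\]
choose one with the largest possible rank at some point. Near that point, its image is a submanifold tangent to every $\xi_i(t)$ with $t>t_j$, since otherwise we could append a factor. These fields generate the Lie algebra, so the rank is $\dim G$. Replacing each factor by a short pulse, we get a finite-dimensional space $\mathcal H$ of smooth controls such that $\mathcal E|_{\mathcal H}$ is somewhere a submersion.

Use graded exponential coordinates, and let $D(h)$ be a maximal minor of the differential of $\mathcal E|_{\mathcal H}$ that is not identically zero. The map $\mathcal E_B(h)=\mathcal E(\dot B+h)$ is a random polynomial on $\mathcal H$. The top-degree part of each component is the corresponding component of $\mathcal E(h)$. Hence the same minor $D_B$ for $\mathcal E_B$ has top-degree part $D$, and is a non-zero polynomial. By Fubini's theorem, there is $h$ such that $D_B(h)\ne0$ almost surely. By the Cameron--Martin theorem, $D_B(0)\neq0$ almost surely.

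Let $B^j$ be the dyadic piecewise linear approximations of $B$. By the Wong--Zakai theorem \cite{IW89}, along a subsequence the polynomials $h\mapsto\mathcal E(\dot B^j+h)$ converge almost surely to $\mathcal E_B$, which is a submersion at $0$. For large $j$, the inverse function theorem gives a small $h_j$ such that $\dot B^j+h_j$ is regular and has end-point $\mathcal E_B(0)$.
\end{proof}

\subsection{Regular loops}

The following result takes the place of the Kalman condition.

\begin{thm}[Regular loops]\label{thm:loops}
Let $x\in\R^n$ and $[s,s+2\sigma]\subset I$. The limit system has a regular control $v$ on $[s,s+2\sigma]$ steering $x$ to $x$. In type I one can require $\|v\|^2\le C\sigma$, where $C$ is uniform for intervals contained in a given bounded set.
\end{thm}

\begin{proof}
Put $t_1=s+\sigma$, $t_2=s+2\sigma$ and $W=c^\eps(s,x;\cdot,\cdot)$. On $[t_1,t_2]$ define
\[
h^\eps=\exp\left(-\frac{W+\Lambda(t-t_1)}{\sigma}\right),\qquad \Lambda=N_1+1+\sup_{[s,t_2]}|\hat g|^2.
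\]
By \eqref{eq:HJ},
\[
\partial_th^\eps\le\frac{h^\eps}\sigma\big(|Y^\eps W|^2+|g^\eps|^2-\Lambda\big),\qquad \sigma\Delta^\eps h^\eps\ge\frac{h^\eps}\sigma\big(|Y^\eps W|^2-N_1\big).
\]
Thus $\partial_th^\eps\le\sigma\Delta^\eps h^\eps$ on any fixed bounded cylinder, for small $\eps$. Moreover $h^\eps\le e^{C_0}$ by \eqref{eq:coercive}, while $h^\eps(t_2,x)\ge e^{-\Lambda}$ because $W(t_2,x)\le0$.

Let $\mathcal R_L$ be the compact set of points that the limit system reaches from $x$, on $[s,t_1]$, with $\|v\|^2\le L\sigma$. Let $0\le\psi\in C_c^\infty(\R^n)$ be equal to one near $\mathcal R_L$. By Lemma \ref{lem:compact}, on any fixed ball and for small $\eps$,
\begin{equation}\label{eq:initial}
h^\eps(t_1,\cdot)\le e^{C_0}\big(\psi+e^{-L/4}\big).
\end{equation}

Let $Z^{t,y}$ be the value at $\tau=t-t_1$ of the solution of
\[
dZ_\tau=\sqrt{2\sigma}\sum_i\hat Y_i(t-\tau,Z_\tau)\circ dB^i_\tau,\qquad Z_0=y.
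\]
It is a polynomial in $y$ whose coefficients have all moments. The function $U(t,y)=\mathbb E\,\psi(Z^{t,y})$ is therefore a classical solution of $\partial_tU=\sigma\hat\Delta U$.

Set $\Theta=1+\sum_ly_l^{2q/\omega_l}$, where $q=\prod_l\omega_l$. Since $\hat\Delta$ lowers weighted degrees, $\sigma\hat\Delta\Theta\le(C_1-1)\Theta$ for some $C_1>0$. For $\eta>0$, the function
\[
e^{C_0}\big(U+e^{-L/4}\big)+\eta e^{C_1(t-t_1)}\Theta
\]
is a strict supersolution for $\partial_t-\sigma\hat\Delta$. It exceeds $e^{C_0}$ on the lateral boundary of a large cylinder. On that cylinder it is also a supersolution for $\partial_t-\sigma\Delta^\eps$, if $\eps$ is small. By \eqref{eq:initial} and the maximum principle, it dominates $h^\eps$. Evaluate at $(t_2,x)$, let $\eta\to0$, and let $\psi$ decrease to the indicator of $\mathcal R_L$. With $Z=Z^{t_2,x}$, and for $L$ large in terms of $\Lambda$ and $C_0$, we obtain
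\begin{equation}\label{eq:probability}
\mathbb P(Z\in\mathcal R_L)\ge e^{-\Lambda-C_0}-e^{-L/4}\ge\tfrac12e^{-\Lambda-C_0}.
\end{equation}

By Brownian scaling, $Z$ is the end-point of the Stratonovich equation on $[0,1]$ with fields $\sqrt2\,\sigma\hat Y_i(t_2-\sigma\tau)$. Lift these fields to a free nilpotent group $G$ generated by their span. The group $G$ acts on $\R^n$, and its orbit map at $x$ is a submersion. By Lemma \ref{lem:brownian}, almost surely $Z$ is the end-point of a regular control $v'$ for these fields. Reversing time, we get a regular control for \eqref{eq:limit} on $[t_1,t_2]$, which steers $Z$ to $x$ and has squared norm $2\sigma\|v'\|^2$. On the event in \eqref{eq:probability} we precede it with a control from $x$ to $Z$. This gives the required loop.

In type I, we use instead a free nilpotent group on generators $e_{ij}$, with $\xi_i(\tau)=\sum_j\tau^je_{ij}$. We send $e_{ij}$ to the coefficient of $\tau^j$ in $\sqrt2\,\sigma\hat Y_i(t_2-\sigma\tau)$. The lifted system does not depend on $s$ or $\sigma$. Hence there is $L'$, independent of them, such that one can take $\|v'\|\le L'$ outside an event of probability less than $\frac12e^{-\Lambda-C_0}$. This yields $\|v\|^2\le C\sigma$.
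\end{proof}

\begin{cor}\label{cor:control}
In type II, there are a neighborhood $O$ of $0$ and a constant $L$ such that $c^\eps(s_0,0;t_0,\cdot)\le L$ on $O$, for small $\eps$.

In type I, for all $x\in\R^n$, $s<t$ and $\eta>0$, there is a neighborhood $O$ of $x$ such that, for small $\eps$,
\[
c^\eps(s',x';t',y')\le\eta,\qquad\forall x',y'\in O,\quad s'\le s,\quad t'\ge t.
\]
\end{cor}

\begin{proof}
Restrict the end-point map to a finite-dimensional affine space through the regular loop, on which it is still a submersion. The rescaled end-point maps converge to it in $C^1$. They therefore join any two points of a fixed neighborhood of $x$, with controls close to the loop. In type I, take the loop on a short subinterval of $[s,t]$, so that its cost is $O(\sigma)$, and use $v=0$ at all other times.
\end{proof}

\section{A splitting argument along smooth geodesics}\label{sec:splitting}

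\begin{thm}[Normal arcs]\label{thm:arc}
A geodesic whose minimal control is smooth is normal on some subinterval.
\end{thm}

Let $\gamma$ be such a geodesic, with minimal control $u(t)$. Translate an arbitrary interior time to $0$, and put $o=\gamma(0)$. Given $p\in T_o^*M$, choose a smooth function $\ell$ with $d_o\ell=p$, and define
\[
\phi(t,P_ty)=\ell(y)+\frac12\int_0^t|u|^2.
\]
Then \eqref{eq:pair} holds, and
\begin{equation}\label{eq:defect}
g_i(t,o)=u_i(t)-\langle p,Y_i(t,o)\rangle
\end{equation}
measures the failure of \eqref{eq:normal}. We assume that $g(t,o)=\kappa t^m+O(t^{m+1})$, and we will show that $\kappa$ can be removed by changing $p$.

Perform the blow-up of type I, and define
\[
w_-^\eps(t,y)=c^\eps(-T/\eps,0;t,y),\qquad w_+^\eps(t,y)=c^\eps(t,y;T/\eps,0),\qquad \mathsf e^\eps=w_-^\eps+w_+^\eps.
\]
Since $\gamma$ is a geodesic, $c^\eps(s,0;t,0)=0$ for all $s<t$. Together with the triangle inequality and \eqref{eq:HJ}, this gives, on compact sets,
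\begin{equation}\label{eq:busemann}
w_\pm^\eps(t,0)=0,\qquad \mathsf e^\eps\ge0,\qquad \Delta^\eps w_\pm^\eps\le C\eps.
\end{equation}
Apply Corollary \ref{cor:control} at the origin, on $[-2,-1]$ and on $[1,2]$. We find a ball $O$ centered at $0$ such that $w_\pm^\eps\le1$ on $\Omega=(-1,1)\times O$. As $\mathsf e^\eps\ge0$, we have $|w_\pm^\eps|\le1$ on $\Omega$.

\subsection{Convergence of the Busemann functions}

For a sequence of functions $F^\eps$ we use the relaxed limits
\[
\underline F(z)=\liminf_{\eps\to0,\ z'\to z}F^\eps(z'),\qquad \overline F(z)=\limsup_{\eps\to0,\ z'\to z}F^\eps(z').
\]
They are lower and upper semi-continuous, respectively. From now on, $\eps$ runs through a sequence along which $w_\pm^\eps$ converge on a countable dense subset of $\Omega$.

\begin{lem}\label{lem:convergence}
For $s<t$ we have $\overline w_-(t,x)\le\underline w_-(s,x)$. Moreover, $\overline w_\pm=\underline w_\pm$ almost everywhere in $\Omega$.
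\end{lem}

\begin{proof}
Fix $\eta>0$, and apply Corollary \ref{cor:control} on two disjoint compact intervals in $(s,t)$. Choose a point $z$ of the dense subset whose time lies between these intervals, and whose position is close to $x$. By the triangle inequality,
\[
\overline w_-(t,x)-\eta\le\lim w_-^\eps(z)\le\underline w_-(s,x)+\eta.
\]
This proves the first claim. It follows that, for fixed $x$, the open intervals $(\underline w_-(t,x),\overline w_-(t,x))$ are pairwise disjoint. At most countably many of them are non-empty, and we conclude by Fubini's theorem. The same argument, with time reversed, applies to $w_+$.
\end{proof}

\subsection{Vanishing of the excess}

We use Bony's invariance theorem \cite[Th\'eor\`eme 2.1]{Bon69}. Let $\mathcal Z$ be relatively closed in an open subset of Euclidean space. Suppose that a smooth vector field is tangent to every sphere touching $\mathcal Z$ from outside, at the point of contact. Then every integral curve meeting $\mathcal Z$ is contained in $\mathcal Z$.

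\begin{lem}\label{lem:excess}
We have $\underline{\mathsf e}=0$ on $\Omega$, and $\mathsf e^\eps\to0$ in $L^1(\Omega)$.
\end{lem}

\begin{proof}
The set $\mathcal Z=\{\underline{\mathsf e}=0\}$ is closed in $\Omega$, and non-empty by \eqref{eq:busemann}. Consider a ball touching $\mathcal Z$ from outside at $z_*=(t_*,y_*)$. After shrinking it, its quadratic defining function $\psi$ satisfies $\psi(z_*)=0$ and $\psi<0$ on $\mathcal Z\setminus\{z_*\}$.

\emph{Step 1: $\hat Y_i\psi(z_*)=0$ for all $i$.} Suppose not. For large $\alpha$, the function $\Psi=e^{\alpha\psi}-1$ satisfies $\hat\Delta\Psi>0$ on a small closed cylinder $\mathcal C$ around $z_*$. For small $\eta>0$, the compact set $\partial\mathcal C\cap\{\Psi\ge-\eta\}$ is disjoint from $\mathcal Z$. On this set, $\mathsf e^\eps$ is bounded below by a positive constant for small $\eps$. Hence there is $\rho>0$ such that
\[
\mathsf e^\eps\ge\rho(\Psi+\eta)\qquad\text{on }\partial\mathcal C.
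\]
Since $\Delta^\eps\mathsf e^\eps\le C\eps$, the maximum principle on each time slice extends this inequality to $\mathcal C$. Thus $\underline{\mathsf e}(z_*)\ge\rho\eta$, a contradiction.

\emph{Step 2: $\partial_t\psi(z_*)=0$.} Along a subsequence, choose $z_\eps\to z_*$ with $\mathsf e^\eps(z_\eps)\to0$. Follow backwards in time an optimal trajectory for $w_-^\eps(z_\eps)$. By the triangle inequality for $w_+^\eps$, we have $\mathsf e^\eps\le\mathsf e^\eps(z_\eps)$ along it.

The cost of any portion contained in $\Omega$ is a difference of two values of $w_-^\eps$, and so is at most $2$. Its control is therefore bounded in $L^2$, and the trajectory remains near $z_*$ for a time independent of $\eps$. By Lemma \ref{lem:compact}, we obtain a trajectory of \eqref{eq:limit} that is contained in $\mathcal Z$ and ends at $z_*$. Exchanging $w_-$ and $w_+$, we obtain one that starts at $z_*$.

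Let $y(t)$ be their concatenation, with control $v\in L^2$. Put $\varrho(t)=\big|\int_{t_*}^t|v|\big|$, so that $\varrho(t)=o(|t-t_*|^{1/2})$. By Step 1, $|\hat Y\psi|\le C(|t-t_*|+\varrho(t))$ along this curve. Therefore
\[
0\ge\psi(t,y(t))=\int_{t_*}^t\big(\partial_t\psi+v\cdot\hat Y\psi\big)=(t-t_*)\,\partial_t\psi(z_*)+o(|t-t_*|).
\]
This holds on both sides of $t_*$, which proves Step 2.

By Bony's theorem, $\mathcal Z$ is invariant under $\partial_t,\hat Y_1,\dots,\hat Y_k$. These fields are bracket-generating on $\Omega$, so $\mathcal Z=\Omega$ by Chow's theorem. Finally, Lemma \ref{lem:convergence} shows that $\mathsf e^\eps\to\underline{\mathsf e}$ almost everywhere, and the convergence is bounded.
\end{proof}

\subsection{Smoothness of the limit}

\begin{lem}\label{lem:smooth}
The functions $w_-^\eps$ converge locally uniformly in $\Omega$ to a smooth function $w$.
\end{lem}

\begin{proof}
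By \eqref{eq:busemann}, the distributions $C\eps-\Delta^\eps w_\pm^\eps$ are non-negative measures. By Lemma \ref{lem:excess}, their sum tends to zero in the sense of distributions. Hence $\Delta^\eps w_-^\eps\to0$ locally in total variation. Put $h^\eps=\exp(-w_-^\eps)$. By \eqref{eq:HJ},
\[
\partial_th^\eps-\frac12\Delta^\eps h^\eps-g^\eps\cdot Y^\eps h^\eps-\frac12|g^\eps|^2h^\eps=\frac12h^\eps\Delta^\eps w_-^\eps.
\]
By Lemma \ref{lem:convergence}, $h^\eps$ converges boundedly and almost everywhere to a function $h\ge e^{-1}$, which solves
\[
\partial_th=\frac12\sum_i\hat Y_i^2h+\hat g\cdot\hat Yh+\frac12|\hat g|^2h
\]
in the sense of distributions. The fields $\partial_t-\hat g\cdot\hat Y,\hat Y_1,\dots,\hat Y_k$ are bracket-generating. By H\"ormander's theorem \cite{Hor67}, $h$ has a smooth representative.

Set $w=-\log h$. Since $w=\underline w_-=\overline w_-$ almost everywhere, semi-continuity gives $\underline w_-\le w\le\overline w_-$ everywhere. For $s<t<s'$, Lemma \ref{lem:convergence} then gives
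\[
w(s',x)\le\underline w_-(t,x)\le\overline w_-(t,x)\le w(s,x).
\]
Letting $s,s'\to t$, we find $\underline w_-=\overline w_-=w$ everywhere, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arc}]
Let $\hat E$ be the end-point map of \eqref{eq:limit} on $[0,\frac12]$, with initial point $0$. By \eqref{eq:value}, the triangle inequality and Lemma \ref{lem:smooth}, all small controls $v$ satisfy
\[
w\big(\tfrac12,\hat E(v)\big)\le\int_0^{1/2}\Big(\frac{|v|^2}2+t^m\kappa\cdot v\Big)dt,
\]
with equality at $v=0$. Differentiating there, we find that $q=d_yw(\frac12,0)$ satisfies $\langle q,\hat Y_i(t,0)\rangle=\kappa_it^m$. In particular,
\[
\langle q,\hat Y_{im}(0)\rangle=m!\,\kappa_i.
\]
The existence of the limit in Proposition \ref{prop:nilpotent} implies that $Y_{ij}(o)$ has no components of weight larger than $m+1+j$. Its part of weight exactly $m+1+j$ is $\hat Y_{ij}(0)$. Let $q'$ be the part of $q$ of weight $2m+1$, regarded as a covector at $o$. Then
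\[
\langle q',Y_{ij}(o)\rangle=0\quad\text{for }j<m,\qquad \langle q',Y_{im}(o)\rangle=m!\,\kappa_i.
\]
If we replace $p$ by $p+q'$, the defect \eqref{eq:defect} becomes $O(t^{m+1})$. By induction from $m=0$, at every interior time equation \eqref{eq:normal} can be solved to any prescribed finite order.

Now fix one base time, and put $\beta_i(t)=(Y_i(t,o),u_i(t))\in T_oM\times\R$. Let $\mathcal S(t)$ be the span of all derivatives, of order at least zero, of the $\beta_i$ at $t$. A change of base time acts on the first component by a fixed linear isomorphism. What we have proved therefore implies that $(0,1)\notin\mathcal S(t)$ at every interior time.

The dimension of $\mathcal S(t)$ is lower semi-continuous, so it is maximal on some interval. On a subinterval, $\mathcal S(t)$ has a smooth basis whose derivatives lie in $\mathcal S(t)$. Thus $\mathcal S(t)$ is constant there. A linear form that vanishes on this subspace and equals one at $(0,1)$ gives \eqref{eq:normal} on that subinterval.
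\end{proof}

\section{Normality and non-branching}\label{sec:normality}

\subsection{Continuation of normal arcs}

Let $\lambda(t)$ be a trajectory of \eqref{eq:H}, with projection $\bar\gamma$, and put $o=\bar\gamma(0)$. The method of characteristics gives a smooth solution of
\[
\partial_t\phi+\tfrac12|X\phi|^2=0
\]
near $(0,o)$, with $d_o\phi(0,\cdot)=\lambda(0)$. We apply Section \ref{sec:reduced} with $u=X\phi$. Then $g\equiv0$ and $P_t(o)=\bar\gamma(t)$.

Perform the blow-up of type II. Its dilations are determined by an interval $[s_0,t_0]$ of negative times. The next lemma shows that they remain adapted at later times. It rules out a higher-order version of the jumps of corank which, by \cite{MR20}, cause normal geodesics to branch.

\begin{lem}\label{lem:weights}
The fields $\eps\,\delta_\eps^*Y_i(t)$ converge in $C^\infty_{\mathrm{loc}}([s_0,T]\times\R^n)$ as $\eps\to0$.
\end{lem}

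\begin{proof}
Let $O$ and $L$ be as in Corollary \ref{cor:control}. Put $W=c^\eps(s_0,0;\cdot,\cdot)$ and $F=(L+2-W)_+$. Since $g=0$, for small $\eps$ the function $F(t,\cdot)$ has compact support in the rescaled chart. Let $\mm_t^\eps=\eps^{-\sum\omega_l}\delta_\eps^*P_t^*\mm$. Its density, the inverse of its density, and the time derivative of its density are uniformly bounded. For $t\in[t_0,T]$, by \eqref{eq:HJ},
\[
\int\partial_tF\,d\mm_t^\eps=\frac12\int|Y^\eps F|^2\,d\mm_t^\eps=\frac12\int F\,\Delta^\eps W\,d\mm_t^\eps\le\frac{N_1}{2(t_0-s_0)}\int F\,d\mm_t^\eps.
\]
At time $t_0$, the support of $F$ is uniformly bounded, by Lemma \ref{lem:compact}. Gronwall's lemma gives a constant $C$, independent of $\eps$, such that
\begin{equation}\label{eq:volume}
\big|\{y\mid c^\eps(s_0,0;T,y)\le L+1\}\big|\le C.
\end{equation}

Let $j\ge1$ be the least integer such that all the fields $\eps^j\delta_\eps^*Y_i(t)$ converge on $[s_0,T]$. Call the limits $Z_i(t)$. They are polynomial and homogeneous of degree $-j$. Suppose that $j\ge2$. Then $Z=Z_i(t_1)$ is non-zero for some $i$ and some $t_1\in(t_0,T)$.

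The flow $e^{\tau Z}$ preserves volume and is a non-constant polynomial in $\tau$. Choose a closed ball $B\subset O$ on which its leading coefficient does not vanish. The sets $e^{\tau Z}(B)$ escape to infinity, so we can select arbitrarily many disjoint ones.

Each map $e^{\tau Z}$ is approximated in $C^1(B)$ by the flow on $[t_0,T]$ of $\sum_iv_iZ_i(t)$, where $v$ is a short pulse near $t_1$. That flow is in turn the $C^1$ limit of the flows of the rescaled systems with control $\eps^{j-1}v$, whose cost tends to zero. For small $\eps$, the set in \eqref{eq:volume} thus contains any prescribed number of disjoint sets of volume at least $|B|/2$. This is a contradiction, so $j=1$.
\end{proof}

\begin{prop}[Continuation]\label{prop:continuation}
If a geodesic $\gamma$ agrees on an interval with the projection $\bar\gamma$ of a trajectory of \eqref{eq:H}, then $\gamma=\bar\gamma$ on the whole domain of $\gamma$.
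\end{prop}

\begin{proof}
Consider a maximal interval of agreement. By time reversal, it is enough to show that its right endpoint is not interior to the domain of $\gamma$. Suppose that it is, and translate it to $0$. Use the construction above, with $T$ so small that $\gamma=\bar\gamma$ on $[-T,0]$.

Write $\gamma(t)=P_t(y(t))$, and write the minimal control of $\gamma$ as $X\phi+v$. Then $y(t)=o$ for $t\le0$. Since $\gamma$ is a geodesic, for small $\tau>0$ we have
\[
c(s_0,o;\tau,y(\tau))\ge\frac12\int_0^\tau|v|^2.
\]
By maximality, $\rho=\int_0^\tau|v|$ is positive. Rescale by $\delta_\rho$, so that the control has $L^1$ norm one. By Lemma \ref{lem:weights}, the rescaled systems converge on $[0,T]$ to a triangular system. Hence $\delta_\rho^{-1}y(\tau)$ remains bounded as $\tau\to0$.

It follows that $y(\tau)\in\delta_{C\rho}(O)$ for a fixed constant $C$. By Corollary \ref{cor:control}, we can reach $y(\tau)$ at time $t_0$ with cost at most $LC^2\rho^2$, and then rest there at no cost. Therefore
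\[
\frac12\int_0^\tau|v|^2\le LC^2\rho^2\le LC^2\tau\int_0^\tau|v|^2,
\]
which is impossible for small $\tau$.
\end{proof}

\subsection{Proofs of the main results}\label{sec:consequences}

\begin{thm}[Normality and non-branching]\label{thm:main}
In a sub-Riemannian metric measure space satisfying $\MCP(K,N)$, every geodesic is normal, geodesics do not branch, and the minimizing Sard property holds at every point.
\end{thm}

\begin{proof}
Let $\gamma$ be a geodesic. By Lemma \ref{lem:sussmann}, its minimal control is smooth on some interval. By Theorem \ref{thm:arc}, $\gamma$ is normal on a smaller interval. By Proposition \ref{prop:continuation}, it is normal on its whole domain. If a second geodesic agrees with $\gamma$ on an interval, the same proposition shows that it coincides with $\gamma$.

Let $\gamma:[0,1]\to M$ be an abnormal geodesic issuing from $x$. Since it is also normal, $\gamma(1)=\exp_x(\lambda)$, where $\lambda\in T_x^*M$ is its initial covector. The smooth map $\exp_x:T_x^*M\to M$ factors through the end-point map, so $\lambda$ is a critical point of $\exp_x$. By Sard's theorem, the critical values of $\exp_x$ form a null set.
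\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monge}]
We use \cite[Theorem 1.1]{CM17}. It states that, in an essentially non-branching $\MCP(K,N)$ space, two measures $\mu_0,\mu_1\in P_2$ with $\mu_0\ll\mm$ are joined by a unique optimal dynamical plan. This plan is induced by a map, and its marginals at times $t<1$ are absolutely continuous. By Theorem \ref{thm:main}, our space is non-branching and all its geodesics are normal. Every optimal plan lifts to an optimal dynamical plan, so the optimal plan is unique as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hessian}]
The geodesic is normal, so we can perform the blow-up of type II at an interior time. Let $E$ and $\hat E$ be the end-point maps on $[s_0,t_0]$, from the origin, for the fields $Y_i$ and $\hat Y_i$ respectively. The map $E$ differs from the usual end-point map by local diffeomorphisms of source and target, so it has the same intrinsic Hessians. For each $v$ we have
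\[
E_l(\eps v)=\eps^{\omega_l}\hat E_l(v)+o(\eps^{\omega_l}),\qquad l=1,\dots,n.
\]
By Theorem \ref{thm:loops}, the image of $\hat E$ contains a neighborhood of $0$. It is invariant under dilations, so $\hat E$ is onto.

It follows that the abnormal covectors are those with $\lambda_l=0$ whenever $\omega_l=1$. The kernel of $D_0E$ is defined by the equations $\hat E_l=0$ for $\omega_l=1$. On this kernel, the Hessian is $2\sum_{\omega_l=2}\lambda_l\hat E_l$. Since $\hat E$ is onto, this form is either zero or indefinite.

Finally, let $G$ be a Carnot group with an Engel quotient. Pulling back suitable coordinates of the Engel group, we get independent linear functions $x_1,x_2$ on the abelianization of $G$, and a smooth function $z$ such that $\dot z=x_2^2\dot x_1$ along horizontal curves. Take a horizontal one-parameter subgroup on which $x_1=t$ and $x_2=0$. It is a geodesic. On any of its segments $dz$ is an abnormal covector, with Hessian $2\int(\delta x_2)^2\,dt$. This form is non-negative and has infinite rank. Its restriction to the kernel, which has finite codimension, is thus non-zero and semidefinite. Hence $\MCP(K,N)$ fails.
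\end{proof}

\appendix

\section{Smooth arcs of geodesics}\label{app:arcs}

This appendix does not use the measure contraction property. Sussmann \cite{Sus14} proved that geodesics of real-analytic structures are analytic on an open dense set of times, by lifting them repeatedly to cotangent bundles. We follow that idea, replacing the orbits of the analytic theory \cite{Nag66} by approximate ones.

\begin{lem}\label{lem:sussmann}
The minimal control $u$ of a geodesic $\gamma$ is smooth on some subinterval.
\end{lem}

\begin{proof}
A \emph{lift of rank $q$} consists of the following data:
\begin{itemize}
\item a manifold $\tilde M$ and a smooth map $\pi:\tilde M\to M$;
\item smooth, pointwise orthonormal maps $a_1,\dots,a_q:\tilde M\to\R^k$;
\item smooth vector fields $Z_1,\dots,Z_q$ on $\tilde M$, with $d\pi(Z_j)=\sum_ia_{ji}X_i$;
\item a curve $\tilde\gamma$ projecting to a subarc of $\gamma$, with control $\tilde u$ for the fields $Z_j$, such that $u=\sum_j\tilde u_ja_j(\tilde\gamma)$.
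\end{itemize}
The manifold $M$ itself gives a lift of rank $k$. Choose a lift of minimal rank $q$. If $q=0$, then $\gamma$ is constant, so we assume that $q\ge1$.

Let $\mathcal L$ be the real Lie algebra generated by the $Z_j$. Let $P_t$ be the local flow of $\sum_j\tilde u_jZ_j$ from a time $t_0$, and put $o=\tilde\gamma(t_0)$. For $Z\in\mathcal L$ we have
\begin{equation}\label{eq:ad}
\frac d{dt}P_t^*Z=\sum_j\tilde u_j\,P_t^*[Z_j,Z].
\end{equation}
Let $r$ bound the step of $M$ along $\gamma$. Let $\mathcal L_t$ be the space of $2r$-jets at $o$ of the fields in $P_t^*\mathcal L$. Its dimension is lower semi-continuous, and hence maximal on some interval. By \eqref{eq:ad}, $\mathcal L_t$ is constant there. After shrinking the interval and changing the base time, we may assume that $\mathcal L_t=\mathcal L_{t_0}$ on $[t_0,t_1]$.

Put $F=\{Z(o)\mid Z\in\mathcal L\}$. Let $E$ be the end-point map of $\dot y=\sum_jv_jP_t^*Z_j$ on $[t_0,t_1]$, with initial point $o$. The image of $D_0E$ is contained in $F$.

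\emph{Step 1: the image of $D_0E$ is $F$.} Suppose not. Then there is a covector $p$ annihilating all the vectors $P_t^*Z_j(o)$, but not $F$. Put $\lambda(t)=(P_t^{-1})^*p$. Choose a shortest iterated bracket $[Z_{j_0},Z]$ that is not annihilated by $\lambda(t)$ for all $t$. Then $\langle\lambda(t),Z\rangle\equiv0$. By \eqref{eq:ad}, $\tilde u(t)$ is almost everywhere orthogonal to $b(\lambda(t))$, where
\[
b(\lambda)=\big(\langle\lambda,[Z_j,Z]\rangle\big)_{j=1}^q.
\]
Near a point $\lambda(t)$ at which $b\ne0$, choose a smooth orthonormal frame $f_1,\dots,f_{q-1}$ of $b^\perp$. Let $\vec Z_j$ denote the cotangent lift of $Z_j$. On an open subset of $T^*\tilde M$, the fields $\sum_jf_{lj}\vec Z_j$, the maps $\sum_jf_{lj}a_j$ and the curve $\lambda$ form a lift of rank $q-1$. This contradicts minimality.

\emph{Step 2: an approximate orbit.} Choose $W_1,\dots,W_\nu\in\mathcal L$ whose values at $o$ are a basis of $F$. For small $s\in\R^\nu$, put $W_s=\sum_ls_lW_l$. The points $e^{W_s}(o)$ form a submanifold $S$, with $T_oS=F$.

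For $Z\in\mathcal L$, every Taylor coefficient of $s\mapsto((e^{W_s})^*Z)(o)$ lies in $F$. The same is then true of the vectors
\[
\int_0^1\big((e^{\tau W_s})^*W_l\big)(o)\,d\tau,\qquad l=1,\dots,\nu,
\]
which form a basis of the pull-back by $e^{W_s}$ of $T_{e^{W_s}(o)}S$. Hence every $Z\in\mathcal L$ is tangent to $S$ to infinite order at $o$.

Take coordinates $y=(y',y'')$ centered at $o$, with $S=\{y''=0\}$. Since $\mathcal L_t=\mathcal L_{t_0}$, the $y''$-component of $P_t^*Z_j$ is $O(|y''|+|y|^{2r})$, uniformly in $t$. By Gronwall's lemma, the $y''$-component of $E(v)$ is $O(\|v\|^{2r})$.

\emph{Step 3: conclusion.} Let $v\in\ker D_0E$. By Step 1 and the implicit function theorem, there are controls $v_\eps=\eps v+O(\eps^2)$ such that the $y'$-component of $E(v_\eps)$ vanishes. By Step 2, $E(v_\eps)=O(\eps^{2r})$.

Project to $M$ the curve with control $\tilde u+v_\eps$. It has a control of energy $\frac12\|\tilde u+v_\eps\|^2$. Since $d$ is $1/r$-H\"older in charts, it ends at distance $O(\eps^2)$ from $\gamma(t_1)$. Minimality of $\gamma$ gives
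\[
\|\tilde u+v_\eps\|^2\ge\|\tilde u\|^2-O(\eps^2)
\]
for both signs of $\eps$. Hence $\tilde u$ is orthogonal to $\ker D_0E$, so it satisfies \eqref{eq:normal} for the fields $Z_j$. Thus $\tilde\gamma$ is the projection of a trajectory of the smooth Hamiltonian $\frac12\sum_j\langle\lambda,Z_j\rangle^2$. It follows that $\tilde u$ and $u$ are smooth on $[t_0,t_1]$.
\end{proof}

\end{document}
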